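\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\newtheorem{claim}{Claim}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem*{question}{Question}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\abs}[1]{\lvert#1\rvert}
\newcommand{\eps}{\varepsilon}
\newcommand{\ONE}{\mathbf{1}}
\newcommand{\GG}{\mathbf{G}}
\newcommand{\CC}{\mathbf{C}}
\newcommand{\mm}{\mathsf{m}}
\newcommand{\pp}{\mathsf{p}}
\newcommand{\EE}{\mathsf{E}}
\newcommand{\BB}{\mathcal{B}}
\newcommand{\Ima}{\operatorname{Im}}

\begin{document}
\title{Pointwise convergence of spherical averages\\
for actions of word hyperbolic groups,\\
and Ces\`aro convergence for Markov semigroups}
\author{Claude}
\date{Autonomous unpublished manuscript}
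\maketitle

\begin{abstract}
For every non-elementary word hyperbolic group, every finite symmetric
generating set and every probability-preserving action, the spherical averages
of a function in $L\log\log L$ converge almost everywhere along each residue
class modulo a fixed integer. The limit is identified. The class $L\log\log L$
is optimal already for the free group, while for groups with property~(T)
convergence holds in all of $L^1$. For Markov semigroups whose spheres grow as
$n^k\lambda^n$, the Ces\`aro means of spherical averages converge almost
everywhere for functions in $L\log^kL$, and this is optimal too.
\end{abstract}

\section{Introduction}

\subsection{Formulation of the main results}

Consider a semigroup $\Gamma$ with identity, generated by a finite set $O$.
Write $\abs g$ for the word length, and $S(n)$, $B(n)$ for the sphere and the
ball of radius~$n$. Given an action of $\Gamma$ by measure-preserving maps
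$T_g$ of a probability space $(X,\nu)$, put
\[
s_n\varphi=\frac1{\#S(n)}\sum_{g\in S(n)}\varphi\circ T_g,\qquad
c_N\varphi=\frac1N\sum_{n=0}^{N-1}s_n\varphi .
\]
One calls $\Gamma$ \emph{Markov} if there are a finite directed graph $\GG$, a
vertex $v_0$, and labels $\xi(e)\in O$ on the edges such that, for every $n$,
the map $e_1\dots e_n\mapsto\xi(e_1)\cdots\xi(e_n)$ is a bijection from the
paths of length $n$ issuing from $v_0$ onto $S(n)$. Word hyperbolic groups are
Markov for every finite symmetric $O$ \cite{GH}.

Bufetov, Khristoforov and Klimenko \cite[Theorem~1]{BKK} proved that for a
Markov semigroup $c_N\varphi$ converges in $L^p$ if $\varphi\in L^p$,
$1\le p<\infty$, and almost everywhere if $\varphi\in L^\infty$. We remove the
Ces\`aro averaging for hyperbolic groups, and we determine how much
integrability is needed, both with and without it.

Let $\Psi(t)=t\log\log(t+e^e)$. The class $L\log\log L$ consists of the
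functions with $\int\Psi(\abs\varphi)\,d\nu<\infty$. A group acts \emph{with
spectral gap} if there are no almost invariant unit vectors in the orthogonal
complement of the invariant functions in $L^2(X,\nu)$.

\begin{theorem}\label{Thm:Main}
Let $\Gamma$ be a non-elementary word hyperbolic group with a finite symmetric
generating set $O$. There exist $q\in\mathbb N$, a normal subgroup $\Gamma_0$ of
finite index, probability measures $w_0,\dots,w_{q-1}$ on $\Gamma/\Gamma_0$, and
a constant $C$, such that the following holds for every measure-preserving
action of $\Gamma$ on a probability space $(X,\nu)$.

\textup{1.} For $\varphi\in L\log\log L$ and $r=0,\dots,q-1$,
\begin{equation}\label{eq:limit}
\lim_{n\to\infty}s_{qn+r}\varphi=
\sum_{c\in\Gamma/\Gamma_0}w_r(c)\,(\EE\varphi)\circ T_c
\end{equation}
almost everywhere and in $L^1$, where $\EE$ is the conditional expectation on
the $\Gamma_0$-invariant sets. Moreover, for all $t>0$,
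\begin{equation}\label{eq:maxLLL}
\nu\Bigl\{\sup_ns_n\abs\varphi>t\Bigr\}\le C\int\Psi(\abs\varphi/t)\,d\nu .
\end{equation}

\textup{2.} If $\Gamma_0$ acts with spectral gap, then \eqref{eq:limit} holds
almost everywhere for every $\varphi\in L^1$.
\end{theorem}

Since property (T) passes to subgroups of finite index, we obtain

\begin{corollary}
If $\Gamma_0$ acts ergodically, for instance if the action of $\Gamma$ is weakly
mixing, then $s_n\varphi\to\int\varphi\,d\nu$ almost everywhere for all
$\varphi\in L\log\log L$. If $\Gamma$ has property \textup{(T)}, then
\eqref{eq:limit} holds almost everywhere for all actions and all
$\varphi\in L^1$.
\end{corollary}

\begin{remark}
Both the period and the weights are needed. Let $X=\{\pm1\}$, $\varphi(x)=x$.

1. Take $\Gamma=\langle a,b\mid a^2=b^3=1\rangle$ and $O=\{a,b^{\pm1}\}$, where
$a$ changes the sign and $b$ acts trivially. Then
$s_{2n}\varphi=(-1)^n\varphi$, so $q=2$ does not always suffice.

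2. Let both free generators of the free group $F_2$ change the sign, and let
$O$ consist of the reduced words of length $1$ or $2$. Then $S(n)$ is the union
of the standard spheres of radii $2n-1$ and $2n$, whose sizes are in the ratio
$1:3$. Hence $s_n\varphi=\varphi/2$ for $n\ge1$. This disproves the conjecture
in \cite{BKK} that the Ces\`aro limit is always $\Gamma$-invariant for
hyperbolic groups. By \eqref{eq:limit}, it is invariant for all actions exactly
when $(w_0+\dots+w_{q-1})/q$ is uniform.
\end{remark}

The integrability condition in Theorem~\ref{Thm:Main} cannot be weakened.

\begin{theorem}\label{Thm:Sharp}
Let $\Gamma=F_2$ with the free generators and their inverses, and let
$\Phi\ge0$ be nondecreasing with $\Phi(t)=o(t\log\log t)$ as $t\to\infty$. There
are an action on a probability space and a function $\varphi\ge0$ with
$\int\Phi(\varphi)\,d\nu<\infty$ and $\sup_ns_n\varphi=\infty$ almost
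everywhere.
\end{theorem}

In an infinite Markov semigroup, $\#S(n)\asymp n^k\lambda^n$ for some
$\lambda\ge1$ and some integer $k\ge0$. The exponent $k$ governs Ces\`aro
convergence.

\begin{theorem}\label{Thm:Cesaro}
\textup{1.} Let $\Gamma$ be a Markov semigroup with
$\#S(n)\asymp n^k\lambda^n$. For every measure-preserving action on a
probability space and every $\varphi\in L\log^kL$, the sequence $c_N\varphi$
converges almost everywhere. In particular, for infinite word hyperbolic
groups, where $k=0$, it does so for every $\varphi\in L^1$.

\textup{2.} For each $k\ge1$ there is a Markov semigroup with
$\#S(n)\asymp n^k(k+1)^n$ and the following property. For every nondecreasing
$\Phi\ge0$ with $\Phi(t)=o(t\log^kt)$, there are an action and a function
$\varphi\ge0$ with $\int\Phi(\varphi)\,d\nu<\infty$ and
$\sup_Nc_N\varphi=\infty$ almost everywhere.
\end{theorem}

Groups with property (T) show that Theorem~\ref{Thm:Sharp} does not extend to
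all hyperbolic groups. We leave open the following.

\begin{question}
For which hyperbolic groups does \eqref{eq:limit} hold almost everywhere for all
actions and all $\varphi\in L^1$?
\end{question}

\subsection{History}

For free groups with free generators, pointwise convergence of $s_{2n}\varphi$
was proved by Nevo and Stein \cite{NS} in $L^p$, $p>1$, and by Bufetov
\cite{Buf} in $L\log L$, using Rota's theorem \cite{Rota}. Tao \cite{Tao},
adapting an example of Ornstein \cite{Orn}, showed that it fails in $L^1$.
Bufetov, Klimenko and Series \cite{BKS} extended the $L\log L$ theorem to
Fuchsian groups with generators coming from suitable fundamental domains. Their
proof, like that of \cite{Buf}, needs a reversible Markov coding, which is not
available for general hyperbolic groups.

In that generality, Ces\`aro convergence was obtained by Fujiwara and Nevo
\cite{FN} for exponentially mixing actions, and in \cite{BKK} and by Pollicott
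and Sharp \cite{PS} for bounded functions. Bufetov and Klimenko \cite{BK}
reached $L^p$, $p>1$, for all Markov semigroups, and Bowen and Nevo \cite{BN}
reached $L\log L$ for hyperbolic groups. The paper \cite{BN} also contains
maximal inequalities for balls and, under an assumption on the boundary, an
ergodic theorem for certain non-uniform weights on spherical shells. Mean
convergence for a class of non-reversible Markovian averages is proved in
\cite{BBR}. As far as we know, convergence of the uniform spherical averages in
general hyperbolic groups is new even for bounded functions, and the class
$L\log\log L$ is new even for free groups.

Several ideas are borrowed. Markov operators were attached to group actions by
Grigorchuk, Thouvenot and Bufetov, see \cite{Buf,BKS}. We use the thickness of
maximal components, due to Gekhtman, Taylor and Tiozzo \cite{GTT1,GTT2}.
Proposition~\ref{Prop:Max} is the maximal inequality of \cite{BN}; we give a
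finite version of their horospherical argument, because we need the dependence
on~$p$. Reversibility is replaced by the absence of drift. For random walks, the
link between zero drift and analyticity appears in work of Mathieu \cite{Mat}
and Dungey \cite{Dun}, and the obstruction caused by drift is discussed in
\cite{BJR}. The endpoint estimates use the filling scheme of Chacon and Ornstein
\cite{CO}; the related method of partial balayage has been applied to maximal
functions by Spector and Stockdale \cite{SS}. The proof of
Theorem~\ref{Thm:Sharp} is a quantitative form of the time-delay idea of
\cite{Orn,Tao}.

\section{Components and operators}\label{Sec:Comp}

The letters $C$, $c$ denote positive constants that may change from line to
line. Let $\Gamma$ be infinite, and discard the vertices of $\GG$ that cannot be
reached from $v_0$. An edge or path $l$ goes from $I(l)$ to $F(l)$ and has
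length $\abs l$ and label $\xi(l)$. Let $\lambda\ge1$ be the spectral radius of
$\GG$. A strongly connected component is \emph{maximal} if its spectral radius
is also $\lambda$. The Perron--Frobenius theorem and the inequality
$\#S(n+1)\le\#O\cdot\#S(n)$ give $\#S(n)\asymp n^k\lambda^n$, where $k+1$ is the
largest number of maximal components visited by one path. Call a path
\emph{transient} if none of its edges lies in a maximal component. There are
$O(\theta^n)$ transient paths of length $n$, for some $\theta<\lambda$.

Let $\CC$ be a maximal component with vertex set $V$, edge set $E$, and positive
right eigenvector $(\rho_u)_{u\in V}$. The numbers
$\pp(e)=\rho_{F(e)}/(\lambda\rho_{I(e)})$ define a Markov chain on $\CC$, in
which a path $l$ has transition probability
\[
\pp(l)=\lambda^{-\abs l}\rho_{F(l)}/\rho_{I(l)} .
\]
Let $\mm(u)$ be its stationary distribution, and put $\mm(l)=\mm(I(l))\pp(l)$.

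From here to the end of Section~\ref{Sec:Adm}, $\Gamma$ is a non-elementary
hyperbolic group. Submultiplicativity and Coornaert's theorem \cite{Coo} give
\begin{equation}\label{eq:growth}
\lambda^n\le\#S(n)\le\#B(n)\le C\lambda^n ,
\end{equation}
so that $k=0$. Every path extends backwards to $v_0$. Therefore
$\abs{\xi(l)}=\abs l$, and different paths from one vertex have different
labels. We also use the following fact.

\begin{theorem}[\cite{GTT1,GTT2}]\label{Thm:Thick}
Let $v$ be a vertex of a maximal component, and let $\Gamma_v$ be the set of
labels of the paths from $v$ to $v$. Then $\Gamma=\BB\Gamma_v\BB$ for some
finite set $\BB\subset\Gamma$.
\end{theorem}

Put $\pi(g)\varphi=\varphi\circ T_g^{-1}$. Spheres are symmetric, so $s_n$ is the
average of $\pi(g)$ over $S(n)$. A \emph{Markov operator} on a probability space
$(Y,\mu)$ is a positive operator on $L^1(Y,\mu)$ that fixes $\ONE$ and preserves
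integrals. Take $Y=X\times V$, $\mu=\nu\times\mm$, and write functions on $Y$ as
$f=(f_u)_{u\in V}$. The formula
\begin{equation}\label{eq:Pn}
(P^nf)_u=\sum_{I(l)=u,\ \abs l=n}\pp(l)\,\pi(\xi(l))f_{F(l)},
\end{equation}
with $l$ running over paths in $\CC$, describes the powers of a Markov operator
$P=P_\CC$. By stationarity,
\begin{equation}\label{eq:energy}
\sum_{\abs l=n}\mm(l)\,\norm{\pi(\xi(l))f_{F(l)}-f_{I(l)}}_2^2
=2\operatorname{Re}\langle f-P^nf,f\rangle .
\end{equation}

\section{The Main Lemma}

For a Markov operator $Q$ write $Mf=\sup_{n\ge0}Q^n\abs f$. For $K\ge1$ let
\[
D_K=\{z\in\mathbb C:\abs{1-z}\le K(1-\abs z)\}.
\]

\begin{definition}
A Markov operator $Q$ is \emph{admissible} with constant $K$ if
\begin{enumerate}
\item[(A1)] $\norm{Mf}_p\le K(p-1)^{-1}\norm f_p$ for $1<p\le2$;
\item[(A2)] for every finite family of polynomials $p_j$,
\[
\sum_j\norm{p_j(Q)f}_2^2\le6\norm f_2^2\sup_{z\in D_K}\sum_j\abs{p_j(z)}^2 .
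\]
\end{enumerate}
\end{definition}

\begin{lemma}\label{Lem:Main}
\textup{1.} Let $Q$ be admissible. For $f\in L^2$ the sequence $Q^nf$ converges,
almost everywhere and in $L^2$, to a $Q$-invariant function. For
$f\in L\log\log L$,
\[
\mu\{Mf>t\}\le C\int\Psi(\abs f/t)\,d\mu ,
\]
where $C$ depends only on $K$.

\textup{2.} If the powers of a Markov operator $Q$ converge in the operator norm
of $L^2$, then $\mu\{Mf>t\}\le C_Q\norm f_1/t$ for all $f\in L^1$.
\end{lemma}

\begin{remark}
The square of a self-adjoint Markov operator is admissible, by Rota's theorem,
Doob's inequality and the spectral theorem. So the even powers of any such
operator converge almost everywhere on $L\log\log L$.
\end{remark}

\begin{proposition}\label{Prop:Adm}
There are $q$ and $K$, independent of the action, such that for every maximal
component $\CC$ the operator $Q=P_\CC^q$ is admissible with constant~$K$, and
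its spectrum in $L^2$ lies in $D_K$.
\end{proposition}

Let us deduce Theorem~\ref{Thm:Main} from these two statements.

\begin{proof}[Proof of Theorem~\ref{Thm:Main}]
1. \emph{The subgroup.} For a vertex $v$ of a maximal component, let
$\Gamma'_v$ be the set of labels of loops at $v$ of length divisible by $q$. The
lengths of loops at $v$ form a subgroup modulo $q$. So any loop can be completed
to one of length divisible by $q$ by appending a loop from a fixed finite list.
After enlarging $\BB$, Theorem~\ref{Thm:Thick} gives
\begin{equation}\label{eq:thick}
\Gamma=\BB\Gamma'_v\BB .
\end{equation}
Let $H_v$ be the group generated by $\Gamma'_v$. Then $\Gamma$ is covered by
finitely many cosets of conjugates of $H_v$, so $H_v$ has finite index by
Neumann's lemma \cite{Neu}. Define $\Gamma_0$ as the intersection of all
conjugates of all the groups $H_v$. If $Qf=f$, then by \eqref{eq:energy} each
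$f_v$ is $H_v$-invariant, and hence $\Gamma_0$-invariant.

2. \emph{Bounded functions.} A path from $v_0$ either avoids the maximal
components or visits exactly one of them, say $\CC$. In the second case cut it,
at its first vertex $u$ and its last vertex $u'$ in $\CC$, into three parts
$l_1l_2l_3$. The paths $l_1$ and $l_3$ are transient. Let $f^{l_3}$ have
$u'$-component $\pi(\xi(l_3))\varphi$ and all other components zero. Summing
over $l_2$ by means of \eqref{eq:Pn}, we get for $\varphi\in L^\infty$
\begin{multline*}
\lambda^{-n}\sum_{g\in S(n)}\pi(g)\varphi=O\bigl((\theta/\lambda)^n\bigr)\\
+\sum_{\CC}\ \sum_{\abs{l_1}+\abs{l_3}\le n}\lambda^{-\abs{l_1}-\abs{l_3}}\,
\frac{\rho_u}{\rho_{u'}}\,\pi(\xi(l_1))
\bigl(P_\CC^{\,n-\abs{l_1}-\abs{l_3}}f^{l_3}\bigr)_u .
\end{multline*}
The sum is dominated, uniformly in $n$, by a convergent numerical series. As
$n\to\infty$ in a residue class modulo $q$, each term converges almost
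everywhere by Lemma~\ref{Lem:Main}. Its limit is $\Gamma_0$-invariant, since
$\Gamma_0$ is normal. The case $\varphi=\ONE$ shows that $\lambda^{-n}\#S(n)$
converges along residue classes, and the limits are at least~$1$. Thus
$s_{qn+r}\varphi$ converges boundedly almost everywhere to a
$\Gamma_0$-invariant function $L_r\varphi$.

For the action on $\Gamma/\Gamma_0$ this says that the limits
\[
w_r(c)=\lim_{n\to\infty}\#(S(qn+r)\cap c)/\#S(qn+r)
\]
exist. Since $\EE$ commutes with $s_n$, we have
$L_r\varphi=\EE L_r\varphi=\lim_ns_{qn+r}\EE\varphi$. This is \eqref{eq:limit}.

3. \emph{Unbounded functions.} Fix $\CC$ and $v$. By \eqref{eq:thick}, every
$g\in S(n)$ equals $b\xi(l)b'$, where $b,b'\in\BB$ and $l$ is a loop at $v$ of
length $qj=n+O(1)$. Let all components of $f$ equal
$\sum_{b'\in\BB}\pi(b')\abs\varphi$. Then \eqref{eq:growth} and \eqref{eq:Pn}
give
\begin{equation}\label{eq:dom}
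\sup_ns_n\abs\varphi\le C\sum_{b\in\BB}\pi(b)(Mf)_v .
\end{equation}
As $\Psi(2t)\le C\Psi(t)$, Lemma~\ref{Lem:Main} yields \eqref{eq:maxLLL}. Apply
\eqref{eq:maxLLL} to $\varphi\ONE_{\{\abs\varphi>j\}}$ and let $j\to\infty$. This
extends almost everywhere convergence from $L^\infty$ to $L\log\log L$.
Convergence in $L^1$ follows by density.

4. \emph{Spectral gap.} Write $L^2(X)=\mathcal H_0\oplus\mathcal H_1$, where
$\mathcal H_0$ consists of the $\Gamma_0$-invariant functions. The operator $Q$
preserves $\mathcal H_0^V$ and $\mathcal H_1^V$. On $\mathcal H_0^V$ it is a
matrix over the group algebra of $\Gamma/\Gamma_0$. Its powers converge strongly
and lie in a finite-dimensional space of operators, so they converge in norm.

The spectrum of $Q$ on $\mathcal H_1^V$ can meet the unit circle only at $1$. If
it did, then $1$ would be an approximate eigenvalue. By \eqref{eq:energy}, for
some $v$ the space $\mathcal H_1$ would contain almost invariant unit vectors
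for $H_v$, and hence for $\Gamma_0$. This is excluded, so $Q^n\to0$ in norm on
$\mathcal H_1^V$. Now part~2 of Lemma~\ref{Lem:Main} and \eqref{eq:dom} give a
weak $(1,1)$ inequality for $\sup_ns_n\abs\varphi$, and we finish as in step~3.
\end{proof}

\section{Proof of Proposition~\ref{Prop:Adm}}\label{Sec:Adm}

Let $d(x,y)=\abs{x^{-1}y}$. Hyperbolicity means that, for some $\delta$,
\begin{equation}\label{eq:4pt}
d(x,y)+d(z,w)\le\max\bigl(d(x,z)+d(y,w),\ d(x,w)+d(y,z)\bigr)+2\delta .
\end{equation}

\begin{proposition}[cf.\ \cite{BN}]\label{Prop:Max}
There is $C$ such that, for every measure-preserving action of $\Gamma$ on a
$\sigma$-finite space and all $1<p\le2$,
\[
\bigl\|\sup_ns_n\abs\varphi\bigr\|_p\le C(p-1)^{-1}\norm\varphi_p .
\]
\end{proposition}

\begin{proof}
1. Suppose that $u\in S(n)$ and $\abs{ua}<n+\abs a-2R$, where $R\in\mathbb N$.
The Gromov product of $u^{-1}$ and $a$ then exceeds $R$. So the points at
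distance $R$ from $1$ on geodesics to $u^{-1}$ and to $a$ are $4\delta$-close.
For a given $a$, this leaves at most $C\lambda^{n-R}$ possibilities for $u$. Fix
$R$ so that this number is at most $\lambda^n/4$.

Put $\Delta=2R+1$, fix $N$, and let $\Sigma=\{w:N-\Delta\le\abs w\le N\}$. If
$\abs g\in\{2n-1,2n\}$ with $1\le n\le N$, write $g=a^{-1}b$ with $\abs a=n$ and
$\abs b\in\{n-1,n\}$. For at least half of the elements $u\in S(N-n)$, both $ua$
and $ub$ lie in $\Sigma$. Hence
\begin{equation}\label{eq:shell}
\#\{w\in\Sigma:wg\in\Sigma\}\ge c\lambda^{-n}\#\Sigma .
\end{equation}

2. For $w\in\Sigma$ let $U_n(w)=\{w'\in\Sigma:d(w,w')\le2n\}$. Applying
\eqref{eq:4pt} with one of the points equal to $1$, we find that on $\Sigma$
\[
d(x,z)\le\max\bigl(d(x,y),d(y,z)\bigr)+\Delta+2\delta .
\]
Also $\#U_n(w)\le C\lambda^n$. This is clear if $n>\abs w$. Otherwise let $m$ be
the point at distance $n$ from $w$ on a geodesic from $1$ to $w$. Then
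\eqref{eq:4pt}, applied to $d(m,w')+d(1,w)$, shows that $U_n(w)$ lies within
$n+\Delta+2\delta$ of $m$.

By these two facts, the Vitali covering argument shows that
\[
\mathcal Mh(w)=\max_{1\le n\le N}\lambda^{-n}\sum_{w'\in U_n(w)}\abs{h(w')}
\]
is of weak type $(1,1)$ and bounded on $\ell^\infty(\Sigma)$, uniformly in $N$.
By the Marcinkiewicz theorem, its norm on $\ell^p(\Sigma)$ is at most $C/(p-1)$.

3. For $\varphi\ge0$ put
\[
H(x,w)=\max_{1\le n\le N}\lambda^{-n}
\sum_{\abs g\le2n,\ wg\in\Sigma}\pi(g)\varphi(x).
\]
Then $H(T_w^{-1}y,w)=\mathcal Mh_y(w)$, where $h_y(w)=\varphi(T_w^{-1}y)$. Since
$\nu$ is invariant,
\[
\frac1{\#\Sigma}\sum_{w\in\Sigma}\norm{H(\cdot,w)}_p^p
\le\Bigl(\frac C{p-1}\Bigr)^p\norm\varphi_p^p .
\]
By \eqref{eq:shell}, the average of $H(x,w)$ over $w\in\Sigma$ is at least
$c\max_{1\le n\le2N}s_n\varphi(x)$. Apply Jensen's inequality and let
$N\to\infty$.
\end{proof}

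By \eqref{eq:Pn}, $(P^n\abs f)_u\le Cs_n\bigl(\sum_{u'}\abs{f_{u'}}\bigr)$. Thus
every power of $P$ satisfies (A1). We turn to (A2).

Fix $v\in V$ and consider closed walks $\gamma$ at $v$ in $\CC$ that may cross
edges in either direction. An edge crossed backwards contributes the inverse of
its label to $\xi(\gamma)$. Let $[\gamma]\in\mathbb Z^E$ record the signed
number of crossings of each edge. The next claim says that the chain has no
drift.

\begin{claim}\label{Clm:Drift}
The vector $\mm=(\mm(e))_{e\in E}$ is a real linear combination of vectors
$[\gamma]$ with $\xi(\gamma)=1$.
\end{claim}

\begin{proof}
Otherwise some linear functional $h$ on $\mathbb R^E$ vanishes on all these
vectors and has $h(\mm)=1$. The rule $\xi(\gamma)\mapsto h([\gamma])$ then
defines a homomorphism $h\colon G\to\mathbb R$ on the group $G$ of labels of all
closed walks at $v$.

Let $D$ be the period of $\CC$, and fix $\eps>0$. For large $n$ divisible by
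$D$, the chain started at $v$ is back at $v$ at time $n$ with probability
bounded away from zero. By the law of large numbers, its path $l$ satisfies
$\abs{h([l])-n}\le\eps n$ with probability tending to $1$. Each loop has
probability $\lambda^{-n}$. So for large such $n$ at least $c\lambda^n$ elements
$g\in S(n)\cap G$ satisfy $\abs{h(g)-n}\le\eps n$, with $c$ independent
of~$\eps$.

Let $G$ act on $\mathbb R$ by $t\mapsto t-h(g)$, and induce this action to
$\Gamma$. The induced space is a countable union of lines, one of which carries
the original action of $G$. On that line let $\varphi$ be the indicator of
$[-3\eps N,3\eps N]$, with $N$ large. Each $t\in[N,2N]$ is within $D$ of a
multiple $n\in[N,2N]$ of $D$, and then $s_n\varphi(t)\ge c$.
Proposition~\ref{Prop:Max} with $p=2$ gives $c^2N\le C\eps N$, which is false
for small~$\eps$.
\end{proof}

\begin{claim}\label{Clm:Range}
There are $q$ and $K$, independent of the action, such that
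$\abs{1-z^q}\le K(1-\abs z)$ whenever $z=\langle Pf,f\rangle$ and $\norm f_2=1$.
\end{claim}

\begin{proof}
Write $\mm=\sum_j\alpha_j[\gamma_j]$, a finite sum with $\xi(\gamma_j)=1$. Let
$\ell_j$ be the sum of the coordinates of $[\gamma_j]$. Then
$\sum_j\alpha_j\ell_j=1$, so the $\ell_j$ are not all zero. Let $q$ be their
greatest common divisor.

Write $z=\abs z\zeta$ with $\abs\zeta=1$, and put $\eps^2=1-\abs z$. We may
assume that $\eps$ is small. With $U_e=\bar\zeta\,\pi(\xi(e))$ we have
$\sum_e\mm(e)\langle U_ef_{F(e)},f_{I(e)}\rangle=\abs z$. Therefore
\[
\sum_e\mm(e)\norm{U_ef_{F(e)}-f_{I(e)}}_2^2=2\eps^2,\qquad
\sum_e\mm(e)a(e)=0,
\]
where $a(e)=\Ima\langle U_ef_{F(e)},f_{I(e)}\rangle$. The first identity and the
connectedness of $\CC$ give $\norm{f_u}_2=1+O(\eps)$ for all $u$.

Let $\gamma_j$ visit the vertices $v=u_0,u_1,\dots,u_L=v$, crossing the edges
$e_i$ with signs $\sigma_i$. Put
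$\psi_i=U_{e_1}^{\sigma_1}\cdots U_{e_i}^{\sigma_i}f_{u_i}$. Then
$\psi_0=f_v$, $\psi_L=\zeta^{-\ell_j}f_v$, and
$\norm{\psi_i-\psi_{i-1}}_2=O(\eps)$. Hence $\zeta^{\ell_j}=1+O(\eps)$ for every
$j$, so $\zeta^q=e^{\mathrm i\beta}$ with $\beta=O(\eps)$. Furthermore,
\[
\sigma_ia(e_i)=\Ima\langle\psi_i-\psi_{i-1},\psi_{i-1}\rangle
=\Ima\langle\psi_i-\psi_{i-1},\psi_0\rangle+O(\eps^2).
\]
Summing over $i$, we get
\[
\sum_e[\gamma_j](e)\,a(e)=\norm{f_v}_2^2\,\Ima\zeta^{-\ell_j}+O(\eps^2)
=-\beta\ell_j/q+O(\eps^2).
\]
Multiply by $\alpha_j$ and sum over $j$. The left-hand side becomes
$\sum_e\mm(e)a(e)=0$, so $\beta=O(\eps^2)$. Finally,
$\abs{1-z^q}\le\abs\beta+q\eps^2=O(\eps^2)$.
\end{proof}

Claim~\ref{Clm:Range} remains true, with a larger $K$, when $q$ is replaced by a
multiple. Choose one $q$ for all maximal components. Then $z^q\in D_K$ for every
$z$ in the closure of the numerical range $W(P)$, and this closure contains the
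spectrum of $P$. The theorem of Crouzeix and Palencia \cite{CP} states that
\[
\norm{\mathbf p(P)}\le(1+\sqrt2)\sup_{z\in W(P)}\norm{\mathbf p(z)}
\]
for every bounded operator $P$ on a Hilbert space and every matrix-valued
polynomial $\mathbf p$. Applied to the column $(p_j(z^q))_j$, it gives (A2).
Proposition~\ref{Prop:Adm} is proved.\qed

\section{Proof of Lemma~\ref{Lem:Main}}

The plan is to restrict $n$ to a sparse set of times, and then to break $f$ into
pieces bounded by $1$, one for each of these times. We begin with the second
step, which is the filling scheme.

\begin{claim}\label{Clm:Fill}
Let $Q$ be a Markov operator, $0\le f\in L^1$, and
$\Lambda\subset\{1,2,\dots\}$. There are functions $g_m\ge0$, vanishing for
$m\notin\Lambda$, and a set $\Omega$, such that $G=\sum_mg_m\le1$,
$\mu(\Omega)\le\norm G_1\le\norm f_1$, and
\begin{equation}\label{eq:fill}
Q^nf=\sum_{m\le n}Q^{n-m}g_m\quad\text{outside $\Omega$, for all }n\in\Lambda .
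\end{equation}
\end{claim}

\begin{proof}
Put $f_0=f$ and, for $n\ge1$,
\[
g_n=\ONE_\Lambda(n)\min\Bigl(Qf_{n-1},\,1-\sum_{m<n}g_m\Bigr),\qquad
f_n=Qf_{n-1}-g_n\ge0 .
\]
By induction, $Q^nf=f_n+\sum_{m\le n}Q^{n-m}g_m$. Integrating gives
$\norm G_1\le\norm f_1$. For $n\in\Lambda$ the function $f_n$ vanishes outside
$\Omega=\{G=1\}$.
\end{proof}

\begin{proof}[Proof of part 2 of Lemma~\ref{Lem:Main}]
The limit $\Pi=\lim Q^n$ is positive and fixes $\ONE$. Since
$Q^n-\Pi=(Q-\Pi)^n$ for $n\ge1$, the convergence is exponentially fast. Take
$f\ge0$ and apply Claim~\ref{Clm:Fill} with $\Lambda=\{1,2,\dots\}$. Outside
$\Omega$,
\[
Q^nf\le\Pi G+\abs{v_n}\le1+\abs{v_n},\qquad
v_n=\sum_{m\le n}(Q^{n-m}-\Pi)g_m .
\]
Young's inequality gives
$\sum_n\norm{v_n}_2^2\le C\sum_m\norm{g_m}_2^2\le C\norm f_1$. Hence
$\mu\{Mf>2\}\le C\norm f_1$, and the statement follows by scaling.
\end{proof}

From now on $Q$ is admissible, and constants depend only on $K$. By (A2),
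\begin{equation}\label{eq:Ritt}
\norm{Q^n(1-Q)}_{L^2\to L^2}\le C/n .
\end{equation}
If $f\in(1-Q)L^2$, then $\sum_n\norm{Q^nf}_2^2<\infty$, so $Q^nf\to0$ almost
everywhere. These functions and the $Q$-invariant ones span a dense subspace of
$L^2$. Together with (A1), this proves the convergence statement of the lemma.
It remains to prove the maximal inequality.

Fix $b\in\mathbb N$ with $2^b\ge4K$, and let $I_i=[2^i,2^{i+1})\cap\mathbb Z$,
$i\ge0$. Let $d$ be a power of $2$, and put $\kappa=2^{b+2}d^2$. Define
$\Lambda$ by taking all of $I_i$ if $2^i\le\kappa$, and the multiples of
$2^i/\kappa$ in $I_i$ otherwise. Thus $\#(\Lambda\cap I_i)\le\kappa$ for all $i$.

\begin{claim}\label{Clm:Sample}
For every real $f\in L^2$ there is $Z\ge0$ with
$\norm Z_2\le C2^{-d}\norm f_2$ and
\[
\sup_{n\ge1}\abs{Q^nf}\le2\sup_{n\in\Lambda}\abs{Q^nf}+Z .
\]
\end{claim}

\begin{proof}
Divide each $I_i$ with $2^i>\kappa$ into $2^b$ windows $[N,N+h)$ of length
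$h=h(N)=2^{i-b}$. In such a window, $\Lambda$ is the progression that starts at
$N$ and has step $h/(4d^2)$. For integers $0\le t\le h$,
\[
Q^{N+t}f=\sum_j\binom tj(Q-1)^jQ^Nf .
\]
At a given point of $Y$, the terms with $j\le d$ form a polynomial $p(t)$ of
degree at most $d$. The other terms contribute at most
\[
Z_N=\sum_{j>d}\binom hj\abs{(Q-1)^jQ^Nf}.
\]
By Markov's inequality for polynomials,
$\max_{[0,h]}\abs{p'}\le2d^2h^{-1}\max_{[0,h]}\abs p$. So $\max_{[0,h]}\abs p$ is
at most twice the maximum of $\abs{p(t)}$ over those $t\in[0,h)$ with
$N+t\in\Lambda$. The required inequality follows, with
$Z=3\bigl(\sum_NZ_N^2\bigr)^{1/2}$.

To estimate $Z$, take $z\in D_K$ and put $s=2^i(1-\abs z)$. For $j\ge1$,
\[
\binom hj\abs{1-z}^j\abs z^N\le\frac{(s/4)^j}{j!}\,e^{-s}\le2^{-j}se^{-s/2}.
\]
The sum of $s^2e^{-s}$ over $i$ is bounded uniformly in $z$. So (A2) gives
\[
\biggl(\sum_N\binom{h(N)}j^2\norm{(Q-1)^jQ^Nf}_2^2\biggr)^{1/2}
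\le C2^{-j}\norm f_2 .
\]
Sum over $j>d$, using Minkowski's inequality.
\end{proof}

\begin{claim}\label{Clm:Piece}
If $0\le f\le2^d$, then outside a set of measure at most $\norm f_1$,
\[
\sup_{n\ge1}Q^nf\le\frac4d+H+Z,
\]
where $H,Z\ge0$, $\norm H_1\le C\log(2d)\norm f_1$ and
$\norm Z_2^2\le C\norm f_1$.
\end{claim}

\begin{proof}
The error term in Claim~\ref{Clm:Sample} has squared norm at most
$C4^{-d}\norm f_2^2\le C\norm f_1$. So it is enough to bound the right-hand side
of \eqref{eq:fill} for $n\in\Lambda$. Let $n\in\Lambda\cap I_i$.

1. \emph{Terms with $m\ge2^{i-1}$.} At most $2\kappa$ of them are nonzero. Put
$\eta=1/(d\kappa)$. The sum of these terms is at most
\[
\frac2d+H_0,\qquad H_0=\sum_m(Mg_m)\ONE_{\{Mg_m>\eta\}} .
\]
Take $p=1+1/\log(1/\eta)$. Since $g_m\le1$, condition (A1) gives
\[
\int_{\{Mg_m>\eta\}}Mg_m\,d\mu\le\eta^{1-p}\Bigl(\frac K{p-1}\Bigr)^p\norm{g_m}_1
\le C\log(1/\eta)\norm{g_m}_1 .
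\]
Hence $\norm{H_0}_1\le C\log(2d)\norm f_1$.

2. \emph{Terms with $m<2^{i-1}$.} Their sum equals
\[
Q^n\sum_{m<2^{i-1}}g_m+Q^{n-2^i}R_i,\qquad
R_i=\sum_{m<2^{i-1}}\bigl(Q^{2^i-m}-Q^{2^i}\bigr)g_m .
\]
It is therefore at most $MG+\bigl(\sum_i(MR_i)^2\bigr)^{1/2}$. By (A1),
$\norm{MG}_2^2\le C\norm G_2^2\le C\norm f_1$. Telescoping gives
\[
R_i=\sum_{j\le i-2}\ \sum_{1\le t<2^{j+1}}Q^{2^i-t}(1-Q)
\sum_{m\in I_j,\ m\ge t}g_m .
\]
The innermost sum lies between $0$ and $G_j=\sum_{m\in I_j}g_m\le1$. By
\eqref{eq:Ritt}, $\norm{R_i}_2\le C\sum_{j\le i-2}2^{j-i}\norm{G_j}_2$. Now (A1)
and Young's inequality give
\[
\sum_i\norm{MR_i}_2^2\le C\sum_j\norm{G_j}_2^2\le C\norm f_1 .\qedhere
\]
\end{proof}

\begin{proof}[End of the proof of Lemma~\ref{Lem:Main}]
Let $f\ge0$ and $d_j=2^{2^j}$, $j\ge0$. Write $f=\sum_jf_j$, where $f_0$ is the
part of $f$ on $\{f\le2^{d_0}\}$ and $f_j$, $j\ge1$, is the part on
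$\{2^{d_{j-1}}<f\le2^{d_j}\}$. Then
\[
J=\sum_j2^j\norm{f_j}_1\le C\int\Psi(f)\,d\mu .
\]
Apply Claim~\ref{Clm:Piece} to each $f_j$ with $d=d_j$, and add the results.
Outside a set of measure at most $J$ we obtain $\sup_{n\ge1}Q^nf\le4+H+Z$. Here
$\norm H_1\le CJ$ and, by the Cauchy--Schwarz inequality,
\[
\norm Z_2\le C\sum_j\norm{f_j}_1^{1/2}\le CJ^{1/2}.
\]
Chebyshev's inequality gives $\mu\{Mf>6\}\le CJ$. It remains to replace $f$ by
$6f/t$.
\end{proof}

This completes the proof of Theorem~\ref{Thm:Main}.

\section{Ces\`aro averages}

\begin{proof}[Proof of part 1 of Theorem~\ref{Thm:Cesaro}]
By \cite[Theorem~1]{BKK}, $c_N\varphi$ converges almost everywhere for bounded
$\varphi$, and bounded functions are dense in $L\log^kL$. By the Banach
principle it suffices to show that $\sup_Nc_N\varphi<\infty$ almost everywhere
for $0\le\varphi\in L\log^kL$. Put $U_l\varphi=\varphi\circ T_{\xi(l)}$ and
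\[
R\varphi=\sum_{l\text{ transient}}\lambda^{-\abs l}U_l\varphi,\qquad
A\varphi=\sum_{\CC\text{ maximal}}\ \sup_L\frac1L
\sum_{l\text{ in }\CC,\ \abs l<L}\lambda^{-\abs l}U_l\varphi .
\]
The operator $R$ is bounded on each $L\log^jL$, $j\ge0$. It also preserves $L^s$
for $s<1$ so close to $1$ that $\theta<\lambda^s$, because
$\int(R\varphi)^s\le\sum_l\lambda^{-s\abs l}\int\varphi^s$.

The construction \eqref{eq:Pn}, applied to $\CC$ with its arrows reversed and
with $U_e$ in place of $\pi(\xi(e))$, again gives a Markov operator. Hopf's
maximal inequality for this operator shows that $A$ is of weak type $(1,1)$, and
$A$ is bounded on $L^\infty$. Thus $A$ maps $L\log^jL$ into $L\log^{j-1}L$ for
$j\ge1$, and it maps $L^1$ into $L^s$. Consequently
\[
\psi=\sum_{j=0}^{k+1}(RA)^jR\varphi
\]
is finite almost everywhere. Every path consists of at most $k+1$ pieces in
maximal components, alternating with transient pieces. Hence
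\[
\sum_{n<L}\lambda^{-n}\sum_{g\in S(n)}\varphi\circ T_g\le L^{k+1}\psi .
\]
Since $\#S(n)\ge cn^k\lambda^n$, the sum of $s_n\varphi$ over $2^i\le n<2^{i+1}$
is at most $C2^i\psi$. So $c_N\varphi\le C\psi$ for all $N$.
\end{proof}

\section{Sharpness}

Both counterexamples are assembled from finite actions by a standard product
construction.

\begin{lemma}\label{Lem:Glue}
Let $A_n$ denote $s_n$ or $c_n$, and let $\omega(t)$ be $\log\log t$ or
$\log^kt$, $k\ge1$. Suppose that for some $c>0$ and arbitrarily large $K$ there
are an action and a function $0\le\varphi\le K$ with
\[
\nu\Bigl\{\sup_nA_n\varphi\ge1\Bigr\}\ge c\,\omega(K)\norm\varphi_1>0 .
\]
Then for every nondecreasing $\Phi\ge0$ with $\Phi(t)=o(t\omega(t))$ there are
an action and $\varphi\ge0$ with $\int\Phi(\varphi)\,d\nu<\infty$ and
$\sup_nA_n\varphi=\infty$ almost everywhere.
\end{lemma}

\begin{proof}
Replace $\Phi(t)$ by $t+\Phi(t)\ONE_{\{t\ge1\}}$. For fixed $j$ we have
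$\sup_{t\le jK}\Phi(t)/t=o(\omega(K))$. Multiplying the given function by $j$
and taking $K$ large, we get an action on $(X_j,\nu_j)$ and $\varphi_j\ge0$ with
\[
\int\Phi(\varphi_j)\,d\nu_j\le2^{-j}\delta_j,\qquad
\delta_j=\nu_j\Bigl\{\sup_nA_n\varphi_j\ge j\Bigr\}>0 .
\]
Let $\Gamma$ act diagonally on the product, over all $j$, of
$\lceil1/\delta_j\rceil$ copies of $X_j$. Let $\varphi$ be the supremum of the
functions lifted from the factors. Their sum is integrable, so the supremum is
attained almost everywhere, and $\int\Phi(\varphi)\le\sum_j2^{1-j}$. For each
$j$, with probability at least $1-1/e$ one of the copies of $X_j$ forces
$\sup_nA_n\varphi\ge j$. These events are independent, so almost surely
infinitely many of them occur.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm:Sharp}]
1. \emph{The action.} Let $m$ be large and $D=4^m$. Let $W$ be the complete
binary tree of depth $D$; the \emph{height} of a vertex is its distance to the
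leaves. On $(\mathbb Z/2^m\mathbb Z)\times W$ draw the edges of each tree
$\{y\}\times W$, and join $(y,w)$ to $(y+1,w)$ whenever $w$ is a leaf. All
degrees are at most $3$. Take two copies of this graph and join each vertex to
its twin by enough parallel edges to make all degrees $4$.

By Petersen's theorem the result is a union of two $2$-factors. Orienting them
gives an action of $F_2$ on the vertex set $X$, with the uniform measure, for
which $4s_1$ is the adjacency operator. The operator $e^{4t(s_1-1)}$ describes
the random walk that crosses each edge at rate $1$. It is given by a radial
probability measure on $F_2$, so it is a convex combination of the $s_n$.

The pair $(y,j)$, where $j$ is the height, is itself a Markov chain. The height
decreases at rate $2$ if $j>0$ and increases at rate $1$ if $j<D$. While $j=0$,
the coordinate $y$ performs a simple random walk. This chain is reversible with
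weights $2^{-j}$, and height $0$ has probability at least $1/2$.

For $y=\sum_{i<m}y_i2^i$ with $y_i\in\{0,1\}$, put
$d(y)=\sum_{i<m}y_i4^i<D/3$. Let $\varphi(y,j)=2^j$ if $j=d(y)$, and
$\varphi(y,j)=0$ otherwise. Then $\norm\varphi_1\le1$ and $\varphi\le2^D$. By
reversibility, with $p_t$ the transition probabilities,
\begin{equation}\label{eq:lower}
\sup_ns_n\varphi(x,0)\ge\sum_yp_{d(x)}\bigl((y,d(y)),(x,0)\bigr).
\end{equation}

2. \emph{The estimate.} Suppose that $x_i=1$, where $i\ge m/2+2$. Consider one
of the $2^i$ numbers $y$ that have $y_i=0$ and agree with $x$ in all higher
digits. Then $\abs{x-y}<2^{i+1}$ and $\abs{d(x)-d(y)-4^i}\le4^i/3$.

Start the chain at $(y,d(y))$, and let $\tau$ be the hitting time of height $0$.
Until it hits $0$ or $D$, the height has drift $-1$ and variance $3$ per unit
time. Kolmogorov's inequality on $[0,D]$ gives $\abs{\tau-d(y)}\le3\cdot2^m$
with probability at least $1/2$. On this event $u=d(x)-\tau$ lies in
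$[4^i/3,\,2\cdot4^i]$.

By reversibility, the height process started at $0$ is at $0$ with probability
at least $1/2$ at every time. Let $\ell\le u$ be the time it spends at $0$ during
$[0,u]$, and let $\mathcal A$ be the event that it is at $0$ at time $u$. By the
Markov property, $\ell\,\ONE_{\mathcal A}$ has mean at least $u/4$. So
$\mathcal A\cap\{\ell\ge u/8\}$ has probability at least $1/8$. Given the
heights, the first coordinate is a simple random walk run for time $\ell$. When
$\ell\in[4^i/24,\,2\cdot4^i]$, the local limit theorem shows that it ends at $x$
with probability at least $c2^{-i}$.

Thus each such $y$ contributes at least $c2^{-i}$ to \eqref{eq:lower}, and each
digit $x_i=1$ with $i\ge m/2+2$ contributes at least $c$. At least half of all
$x$ have $m/5$ or more such digits. Hence $\sup_ns_n\varphi\ge cm$ on a set of
measure at least $1/4$. Since $\log\log2^D\asymp m$, Lemma~\ref{Lem:Glue}
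applies to the functions $\varphi/(cm)$.
\end{proof}

\begin{proof}[Proof of part 2 of Theorem~\ref{Thm:Cesaro}]
1. \emph{The semigroup.} Take letters $a_{i,j}$, $0\le i,j\le k$, and call $i$
the \emph{type} of $a_{i,j}$. Identify two distinct words exactly when they have
the same sequence of types and this sequence fails to be nondecreasing. This is
a length-preserving congruence; let $\Gamma$ be the quotient. Every element has
a unique representative that has nondecreasing types or uses only the letters
$a_{i,0}$. These representatives form a prefix-closed regular language, so
$\Gamma$ is Markov. Also
\[
(k+1)^n\tbinom{n+k}k\le\#S(n)\le2(k+1)^n\tbinom{n+k}k .
\]
Any measure-preserving maps $T_0,\dots,T_k$ define an action, with $a_{i,j}$
acting as~$T_i$. For $\varphi\ge0$,
\begin{equation}\label{eq:multi}
c_{(k+1)L}\varphi\ge\frac c{L^{k+1}}\sum_{0\le n_0,\dots,n_k<L}
\varphi\circ T_0^{n_0}\cdots T_k^{n_k}.
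\end{equation}

2. \emph{The action.} Let $m$ be large. Order lexicographically the tuples
$J=(j_0,\dots,j_k)$ of positive integers with sum $m$; there are at least $cm^k$
of them. Let $d(J)$ be $m+1$ times the position of $J$ in this order. Let $Z$ be
the set of binary strings with $m$ \emph{visible} digits $z_1,\dots,z_m$ and
$\max_Jd(J)+1$ \emph{hidden} digits. The \emph{level} of a string is the largest
index of a nonzero visible digit, or $0$ if there is none. Put $X=Z^{k+1}$, with
the uniform measure.

The map $T_i$ changes only the coordinate $x_i$. It adds $1$ to $x_i$, read as a
binary number modulo $\#Z$, and the order of significance of the digits depends
on the levels of $x_0,\dots,x_{i-1}$. We choose this order so that, for every
$J$ beginning with these levels, two conditions hold:
\begin{itemize}
\item the visible digits among the lowest $d(J)$ digits are exactly
$z_1,\dots,z_{j_i}$;
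\item the next digit is hidden.
\end{itemize}
This is possible because $j_i$ is nondecreasing among the tuples with a given
beginning $(j_0,\dots,j_{i-1})$, and the numbers $d(J)$ are at least $m+1$
apart. Each $T_i$ is a bijection of $X$.

Let $\varphi=2^m$ where all coordinates have level $0$, and $\varphi=0$
elsewhere. Let $X_J$ be the set where, for each $i$, the coordinate $x_i$ has
level $j_i$ and its digit number $d(J)+1$, in the corresponding order, is zero.
These sets are disjoint, and $\nu(X_J)=4^{-k-1}\norm\varphi_1$.

Take $x\in X_J$ and $L=2^{d(J)}$. As $n_i$ runs from $0$ to $L-1$, the lowest
$d(J)$ digits of $x_i$ take every value once, and no higher visible digit
changes. The level is therefore $0$ for a proportion $2^{-j_i}$ of the values of
$n_i$. In \eqref{eq:multi} the map $T_i$ is applied before $x_0,\dots,x_{i-1}$
have moved. So the right-hand side at $x$ equals $c\,2^m\prod_i2^{-j_i}=c$. Thus
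$\sup_Nc_N\varphi\ge c$ on a set of measure at least $cm^k\norm\varphi_1$, while
$\varphi\le2^m$. Lemma~\ref{Lem:Glue} completes the proof.
\end{proof}

\end{document}
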